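\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Dis}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Rea}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
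\newcommand{\dS}{\,{\rm d}S}
\newcommand{\ddt}{\frac{{\rm d}}{{\rm d}t}}
\newcommand{\Ov}[1]{\overline{#1}}

\begin{document}

\title{\bf Unconditional approximate controllability in small time of compressible viscous fluids by inflow/outflow boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the isentropic Navier--Stokes system in a bounded two or three dimensional domain is globally approximately controllable from the boundary in arbitrarily small time. The target may be any constant state, including rest, or any smooth state independent of one space variable. A single choice of inflow/outflow data steers \emph{every} weak solution whose initial energy lies below a given bound. Targets without symmetry are reached up to a constant vector added to the velocity.
\end{abstract}

{\small
\noindent
{\bf 2020 Mathematics Subject Classification:} (primary) 93 B 05, 35 Q 30; (secondary) 76 N 25, 35 D 30

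\tableofcontents
}

\section{Introduction}
\label{i}

A central question in the control of continua is whether a fluid can be brought from an arbitrary state to a desired one by acting only on the boundary of its container. We study this question for the \emph{isentropic Navier--Stokes (NS) system}
\begin{align}
\partial_t \vr + \Div (\vr \vu) &= 0, \label{i1}\\
\partial_t (\vr \vu) + \Div (\vr \vu \otimes \vu) + \nabla p(\vr) &= \Div \St(\nabla \vu) \label{i2}
\end{align}
in $(0,T) \times \Omega$, where $\Omega \subset \R^d$, $d = 2,3$, is a bounded domain with smooth boundary. Here $\vr$ is the density and $\vu$ the velocity. The pressure and the viscous stress are
\begin{align}
p(\vr) &= a \vr^\gamma, \quad a > 0,\ \gamma > \frac d2, \label{i3}\\
\St(\nabla \vu) &= \mu \Big( \nabla \vu + \nabla^t \vu - \frac 2d \Div \vu\, \mathbb{I} \Big) + \lambda \Div \vu\, \mathbb{I}, \quad \mu > 0,\ \lambda \geq 0. \label{i4}
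\end{align}
The controls are the boundary velocity and the density of the incoming fluid,
\begin{equation} \label{i5}
\vu = \vu_B \ \mbox{on}\ \partial \Omega, \qquad \vr = \vr_B \ \mbox{on}\ \{ x \in \partial \Omega \ | \ \vu_B \cdot \vn < 0 \},
\end{equation}
with $\vn$ the outer normal. Two problems are considered. In both of them the time $T>0$ is as short as we please, and the initial data are large and may contain vacuum.

\begin{itemize}
\item {\bf Control to a prescribed state.} Find $\vr_B$, $\vu_B$ so that the fluid is close to a given target $(\vr_1, \vu_1)$ at time $T$. The basic example is a fluid at rest with a prescribed constant density. We solve the problem for all smooth targets that are independent of one space variable.

\item {\bf Control up to a uniform motion.} Do the same for the target $(\vr_1, \vu_1 + K \ve)$, where $\ve$ is a unit vector and the constant $K$ is at our disposal. We solve this problem for all smooth targets.
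\end{itemize}

For incompressible fluids, global controllability in small time was conjectured by J.-L.~Lions. It was established in several settings by Coron and Fursikov \cite{CoFu}, Fursikov and Imanuvilov \cite{FuIm2}, and Coron, Marbach, and Sueur \cite{CMS}. In those works the pressure sets the whole fluid in motion at once, which has no counterpart in a compressible medium.

The controllability results for \eqref{i1}, \eqref{i2} known to us are local. Ervedoza, Glass, Guerrero, and Puel \cite{EGGP} treated one space dimension, see also Ervedoza and Savel \cite{ErSa}. The closest result is that of Ervedoza, Glass, and Guerrero \cite{EGG}, extended to heat conducting fluids by Molina \cite{M}. Using controls on the whole boundary, they reach a constant state exactly, on three conditions: the data are close to it in $H^2$, its velocity is not zero, and $T$ exceeds the time this velocity needs to cross $\Omega$. The last two conditions reflect obstructions to null controllability of the linearized system, see Chowdhury, Ramaswamy, and Raymond \cite{CRR} and Maity \cite{Mai}. For large data, weak solutions in a closed container approach an equilibrium of the same mass as $t \to \infty$, see Feireisl and Petzeltov\'a \cite{FePe} and, for uniform exponential rates, Song and Xiong \cite{SoXi}. We are not aware of a multidimensional boundary controllability result for large data in a prescribed time. Theorem \ref{T1} below shows that approximate controllability requires none of the three conditions.

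Our starting point is an idea of Feireisl, Gwiazda, and \'Swierczewska-Gwiazda \cite{FGS}. If the relative energy is taken with respect to an \emph{expanding} steady flow, maintained by inflow and outflow, the quadratic terms in the relative energy inequality become dissipative. In particular, the positive divergence damps the density. They deduced that certain radially symmetric steady states attract all weak solutions as $t \to \infty$. The relative energy method goes back to Dafermos \cite{Da} and, for the NS system, to Feireisl, Jin, and Novotn\'y \cite{FJN}. A related sign condition underlies the uniqueness of rarefaction waves, see Chen and Chen \cite{ChCh}, Feireisl and Kreml \cite{FeKr}.

We use such a flow as a control, following the philosophy of Coron's return method \cite{Co}. A very dense and very fast expanding flow erases the initial data in a short time. A centered rarefaction wave, which solves the NS system exactly, then brings the fluid down to a state of moderate size. Next, the fluid is accelerated to a speed $K$ and replaced by fluid in the target state. The error of this replacement is $O(e^{-\Lambda K})$ for every $\Lambda$. Finally, a shear flow stops the fluid and amplifies the error only by a factor $e^{CK}$. Shear flows governed by a heat equation were used to control incompressible fluids by Guerrero, Imanuvilov, and Puel \cite{GIP}. Sending waves through the domain is a familiar device for hyperbolic systems, see Glass \cite{Gl} and Li \cite{Li}.

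Section \ref{m} introduces the weak solutions and the reference flows, and states the results. In Section \ref{r}, we show that weak solutions can be made to follow a reference flow. The theorems are proved in Section \ref{c}.

\section{Control problem, weak solutions, and main results}
\label{m}

Let $P(\vr) = p(\vr)/(\gamma - 1)$ be the pressure potential, and set
\[
P(\vr | R) = P(\vr) - P'(R)(\vr - R) - P(R).
\]
A \emph{state} is a pair $X = (\vr, \vm)$ with $\vr \geq 0$ and finite energy
\[
E(X) = \int_\Omega \Big( \frac{|\vm|^2}{2 \vr} + P(\vr) \Big) \dx .
\]
Here $\vm = 0$ and $|\vm|^2/\vr = 0$ on the vacuum set. A \emph{regular state} is a pair $Z = (R, \vU)$ of a density $R > 0$ and a velocity $\vU$, both smooth near $\Ov{\Omega}$. It is identified with the state $(R, R \vU)$. A \emph{regular trajectory} is a family of regular states that is smooth in $(t,x)$ on a compact time interval. For a constant vector or a vector field $\vb$, we write $Z + \vb = (R, \vU + \vb)$. The distance of a state from a regular state is measured by the relative energy
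\begin{equation} \label{m1}
\E(X | Z) = \int_\Omega \Big( \frac{|\vm - \vr \vU|^2}{2 \vr} + P(\vr | R) \Big) \dx .
\end{equation}
As usual, $f \lesssim g$ means $f \leq C g$, and $f \approx g$ means $f \lesssim g \lesssim f$.

\subsection{Weak formulation}
\label{wf}

Suppose first that $\vr_B > 0$ and $\vu_B$ are smooth and independent of time. Put $[s]^+ = \max\{s,0\}$ and $[s]^- = \min \{s,0\}$. A \emph{weak solution} on $[t_0,t_1]$ with initial state $(\vr_0, \vm_0)$ belongs to the class
\[
0 \leq \vr \in C_{\rm w}([t_0,t_1]; L^\gamma(\Omega)), \quad
\vr \vu \in C_{\rm w}([t_0,t_1]; L^{\frac{2\gamma}{\gamma + 1}}(\Omega)), \quad
\vu - \vu_B \in L^2(t_0,t_1; W^{1,2}_0(\Omega)).
\]
It attains the initial state, and its density has a non--negative trace on the outflow boundary. For all $\tau \in [t_0,t_1]$, $\varphi \in C^1([t_0,t_1] \times \Ov{\Omega})$, and $\bphi \in C^1_c([t_0,t_1] \times \Omega; \R^d)$, it satisfies
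\begin{align*}
\Big[ \int_\Omega \vr \varphi \dx \Big]_{t_0}^\tau
&= \int_{t_0}^\tau \!\! \int_\Omega \vr ( \partial_t \varphi + \vu \cdot \nabla \varphi ) \dx \dt
- \int_{t_0}^\tau \!\! \int_{\partial \Omega} \varphi \big( \vr_B [\vu_B \cdot \vn]^- + \vr [\vu_B \cdot \vn]^+ \big) \dS \dt, \\
\Big[ \int_\Omega \vr \vu \cdot \bphi \dx \Big]_{t_0}^\tau
&= \int_{t_0}^\tau \!\! \int_\Omega \Big( \vr \vu \cdot \partial_t \bphi + \big( \vr \vu \otimes \vu + p(\vr) \mathbb{I} - \St(\nabla \vu) \big) : \nabla \bphi \Big) \dx \dt .
\end{align*}
We also require the energy inequality
\begin{align}
&\ddt \int_\Omega \Big( \frac 12 \vr |\vu - \vu_B|^2 + P(\vr) \Big) \dx
+ \int_{\partial \Omega} \big( P(\vr_B) [\vu_B \cdot \vn]^- + P(\vr) [\vu_B \cdot \vn]^+ \big) \dS \nonumber \\
&\quad \leq - \int_\Omega \Big( \St(\nabla \vu) : \nabla (\vu - \vu_B) + \vr (\vu \cdot \nabla \vu_B) \cdot (\vu - \vu_B) + p(\vr) \Div \vu_B \Big) \dx \label{m2}
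\end{align}
in the sense of distributions in $(t_0,t_1)$. The essential upper limit of the first integral as $t \to t_0$ must not exceed its value at the initial state.

Under \eqref{i3}, \eqref{i4}, such a solution exists for every initial state of finite energy, with no restriction on the size of the data. We refer to Feireisl and Novotn\'y \cite[Chapters 3 and 9]{FeNo}, see also Chang, Jin, and Novotn\'y \cite{CJN}. Uniqueness is not known and is not needed.

Our controls are piecewise constant in time. A \emph{control} on $[0,T]$ consists of a partition $0 = t_0 < \dots < t_N = T$ and of a smooth time independent pair $(\vr_B, \vu_B)$, $\vr_B > 0$, for each subinterval. A \emph{controlled solution} $X(t) = (\vr, \vr \vu)(t)$ is a concatenation of weak solutions on the subintervals, each starting from the final value of the preceding one. The final values have finite energy by weak lower semicontinuity. Hence controlled solutions exist for every control and every initial state.

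\subsection{Reference solutions}
\label{s}

Set $\theta = (\gamma - 1)/2$, and let $c(R) = \sqrt{p'(R)}$ be the speed of sound. Write $x = (x', x_d)$. After a translation, we may suppose that
\begin{equation} \label{s1}
\Ov{\Omega} \subset G \times \R, \quad \mbox{where}\ G \subset \R^{d-1} \ \mbox{is an open ball with}\ \Ov{G} \subset \{ x_1 > 2 + 1/\theta \}.
\end{equation}

\subsubsection{Expanding inviscid flows}

We begin with smooth solutions of the Euler system
\begin{equation} \label{s2}
\partial_t R + \Div (R \vU) = 0, \qquad \partial_t \vU + \vU \cdot \nabla \vU + \nabla P'(R) = 0 .
\end{equation}
Let $\ve$ be a unit vector and $\vb \in \R^d$. For flows depending only on $t$ and $y = x \cdot \ve$, the quantities $\vU \cdot \ve \pm c/\theta$ are transported with the speeds $\vU \cdot \ve \pm c$. Therefore the formulae
\begin{equation} \label{s3}
\vU = \vb + \frac{c}{\theta}\, \ve, \qquad w = \vb \cdot \ve + \Big( 1 + \frac 1\theta \Big) c
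\end{equation}
define a solution of \eqref{s2}, a simple wave, whenever $w > \vb \cdot \ve$ solves $\partial_t w + w \partial_y w = 0$. The choice $\ve = \ve_1$, $\vb = 0$, $w = x_1/t$ gives the \emph{centered fan} $Z_f(t) = (R_f, \vU_f)(t)$,
\begin{equation} \label{s4}
c(R_f) = \frac{\gamma - 1}{\gamma + 1} \frac{x_1}{t}, \qquad \vU_f = \frac{2}{\gamma + 1} \frac{x_1}{t} \ve_1, \qquad t > 0,\ x_1 > 0 .
\end{equation}
Its velocity is linear in $x$, so the fan solves the NS system as well. The matrix $\nabla \vU_f$ is symmetric and non--negative.

\begin{Lemma}[{\bf From a steady expanding flow to the fan}] \label{L1}
There are $S, s_*, \kappa > 0$ and a solution $Z^E = (R^E, \vU^E)$ of \eqref{s2}, continuous on $(-\infty, S] \times \Ov{\Omega}$, with the following properties.
\begin{enumerate}
\item[(i)] For $t \leq 0$, it is a time independent regular state, and $\xi \cdot \nabla \vU^E \cdot \xi \geq \kappa |\xi|^2$ in $\Ov{\Omega}$ for all $\xi \in \R^d$.
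\item[(ii)] On $[0,S]$, it consists of three regular trajectories.
\item[(iii)] $Z^E(S) = Z_f(s_*)$ in $\Ov{\Omega}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We construct the pieces in reverse order and then join them by shifts in time. Let $Z_a$ be the constant state with $c = 1$ and $\vU = \ve_1/\theta$. Let $B$ be an open ball containing $\Ov{\Omega}$.

\emph{From $Z_a$ to the fan.} Take \eqref{s3} with $\ve = \ve_1$, $\vb = 0$. Prescribe a smooth non--decreasing $w(1,y)$, equal to $y$ for $y \leq 1$ and to $1 + 1/\theta$ for $y \geq 2 + 1/\theta$. The characteristics do not cross for $t \geq 1$. Thus $w$ is smooth, positive for $y > 0$, and equal to $y/t$ for $0 < y \leq t$. By \eqref{s1}, the wave coincides in $\Ov{\Omega}$ with $Z_a$ at $t = 1$, and with $Z_f(s_*)$ at $t = s_* = \max_{\Ov{\Omega}} x_1$.

\emph{From a supersonic constant state to $Z_a$.} Take \eqref{s3} with $\ve = \ve_2$, $\vb = (\ve_1 - \ve_2)/\theta$. The value $w = 1$ corresponds to $Z_a$. At $w = 0$ we have $c = 1/(1+\theta)$ and $|\vU|^2 = \theta^{-2} + c^2 > c^2$. Hence the state $Z_b = (R_b, \vU_b)$ corresponding to a small $w_0 \in (0,1)$ satisfies $|\vU_b| > c_b = c(R_b)$.

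Choose a smooth $g : \R \to [w_0,1]$, equal to $w_0$ near $-\infty$ and to $1$ near $+\infty$, such that $|g'| \sup_B |x_2| \leq w_0^2/2$. By the contraction principle and the implicit function theorem, the equation
\[
w = g(t - x_2/w)
\]
has a unique smooth solution in $\R \times B$. Differentiation gives $\partial_t w + w \partial_{x_2} w = 0$. The associated wave equals $Z_b$ in $B$ for all sufficiently negative $t$, and $Z_a$ for all sufficiently large $t$.

\emph{The steady flow.} Place a source at $x_0 = - D \vU_b/|\vU_b|$, with $D$ large. Put $r = |x - x_0|$, $\omega = (x - x_0)/r$, and $\vU = q \omega$. A steady solution of \eqref{s2} is determined by
\[
(r/D)^{d-1} R q = R_b |\vU_b|, \qquad \tfrac 12 q^2 + P'(R) = \tfrac 12 |\vU_b|^2 + P'(R_b).
\]
As $|\vU_b| \neq c_b$, these relations define $R$ and $q$ as smooth functions of $r/D$ near $r/D = 1$, with values $R_b$ and $|\vU_b|$ at that point. Differentiating them, we find
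\[
\partial_r q = \frac{(d-1) c^2 q}{r (q^2 - c^2)} > 0, \qquad
\nabla \vU = \partial_r q\ \omega \otimes \omega + \frac qr\, (\mathbb{I} - \omega \otimes \omega).
\]
Consequently, for large $D$, the flow $Z_D = (R, \vU)$ is defined on $\Ov{B}$ and has a positive definite velocity gradient there. Moreover, $Z_D \to Z_b$ in $C^m(\Ov{B})$ as $D \to \infty$, for every $m$.

\emph{From the steady flow to $Z_b$.} Fix $c' \in (c_b, |\vU_b|)$ and $S_1 > \operatorname{diam} B/(|\vU_b| - c')$. Solve \eqref{s2} in $\R^d$ with the data $Z_b + \chi (Z_D - Z_b)$, where $\chi \in C^\infty_c(B)$ and $\chi = 1$ on $\Ov{\Omega}$. We use the local theory of symmetric hyperbolic systems \cite[Chapter 2]{Maj}. For large $D$, the solution is smooth on $[0,S_1]$ and uniformly close to $Z_b$. By finite speed of propagation, it equals $Z_b$ at all points whose distance from $B + t \vU_b$ exceeds $c' t$. At $t = S_1$, this includes all of $B$. We fix such a $D$ and take $Z^E = Z_D$ for $t \leq 0$.
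\end{proof}

\subsubsection{Shear flows}

The next lemma changes the speed of the fluid in the direction $\ve_d$. It is here that $d \geq 2$ and $\mu > 0$ are essential.

\begin{Lemma}[{\bf Braking by shear}] \label{L2}
Let $Z = (R, \vU)$, $R > 0$, be a solution of the NS system that is independent of $x_d$ and smooth for $t \in [t_0,t_1]$ and $x'$ near $\Ov{G}$. Then there is $w = w(t,x') \in C^\infty([t_0,t_1] \times \Ov{G})$ with
\[
w(t_0, \cdot) = 1, \qquad w(t_1, \cdot) = 0,
\]
such that $Z + K w \ve_d$ and $Z + K (1 - w) \ve_d$ solve the NS system in $G \times \R$ for every $K \in \R$.
\end{Lemma}

\begin{proof}
Nothing depends on $x_d$. Thus adding $K w \ve_d$ to the velocity affects neither \eqref{i1} nor the first $d-1$ components of \eqref{i2}. The last component remains valid if
\begin{equation} \label{s5}
R \big( \partial_t w + \vU' \cdot \nabla_{x'} w \big) = \mu \Delta_{x'} w, \qquad \vU' = (U_1, \dots, U_{d-1}).
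\end{equation}
If $w$ solves \eqref{s5}, so does $1 - w$.

We apply the theorem of Fursikov and Imanuvilov \cite[Chapter I]{FuIm1}. It concerns a linear uniformly parabolic equation of second order with smooth coefficients, in a bounded smooth domain $O$ with zero Dirichlet data. It asserts that any $L^2$ initial datum can be driven to zero, in any positive time, by an $L^2$ source supported in a prescribed non--empty open subset of $O$.

Take for $O$ a ball slightly larger than $G$, and support the source away from $\Ov{G}$. Choose an initial datum in $C^\infty_c(O)$ equal to $1$ near $\Ov{G}$. By interior parabolic regularity, the controlled solution is smooth on $[t_0,t_1] \times \Ov{G}$.
\end{proof}

\subsubsection{Smooth solutions in the whole space}

Let $C^\infty_b$ denote the functions that are bounded together with all their derivatives. We need the classical local existence theorem going back to Nash \cite{Na} and Itaya \cite{It}. Initial data in $C^\infty_b(\R^d)$, with density bounded away from zero, generate a unique solution of the NS system in $C^\infty_b([0,t_*] \times \R^d)$ for some $t_* > 0$. Its density stays bounded away from zero. We apply this only to compactly supported perturbations of a constant state, or of a datum that depends on $x'$ alone and is constant for large $|x'|$. For such data the theorem also follows from the usual $H^m$ energy method.

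\begin{Lemma}[{\bf Far field}] \label{L3}
Let $(R, \vU)$ and $(\widetilde R, \widetilde \vU)$ be two such solutions on $[0,t_*]$ whose initial data agree outside a compact set. Then for every $\Lambda > 0$ there is $C_\Lambda$ such that
\[
\int_{\Omega + y} \big( |R - \widetilde R|^2 + |\vU - \widetilde \vU|^2 \big)(t,x) \dx \leq C_\Lambda e^{- \Lambda |y|}
\quad \mbox{for all}\ y \in \R^d,\ t \in [0,t_*].
\]
\end{Lemma}

\begin{proof}
The differences $r = R - \widetilde R$ and $\vv = \vU - \widetilde \vU$ satisfy
\begin{align*}
\partial_t r + \vU \cdot \nabla r &= O(|r| + |\vv| + |\nabla \vv|), \\
R (\partial_t \vv + \vU \cdot \nabla \vv) + \nabla \big( p(R) - p(\widetilde R) \big) - \mu \Delta \vv - \lambda' \nabla \Div \vv &= O(|r| + |\vv|),
\end{align*}
with $\lambda' = \lambda + \mu (1 - 2/d) \geq 0$. Put $\phi(x) = e^{-\Lambda |x - y|}$, so that $|\nabla \phi| \leq \Lambda \phi$. Multiply the equations by $\phi r$ and $\phi \vv$, respectively, and integrate by parts. This gives
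\[
\ddt \int_{\R^d} \phi \big( r^2 + R |\vv|^2 \big) \dx + 2 \mu \int_{\R^d} \phi |\nabla \vv|^2 \dx
\lesssim (1 + \Lambda) \int_{\R^d} \phi \big( |r| + |\vv| \big) \big( |r| + |\vv| + |\nabla \vv| \big) \dx .
\]
By the inequalities of Young and Gronwall, the first integral is at most $e^{C(1 + \Lambda^2) t}$ times its initial value. The initial value is at most $C_\Lambda e^{-\Lambda |y|}$. Finally, on $\Omega + y$ the weight $\phi$ has a positive lower bound independent of $y$.
\end{proof}

\subsection{Main results}
\label{mm}

\begin{Theorem}[{\bf Control to a prescribed state}] \label{T1}
Let $\Omega \subset \R^d$, $d = 2,3$, be a bounded smooth domain, and let \eqref{i3}, \eqref{i4} hold. Let $\vr_1 > 0$ and $\vu_1$ be smooth functions on $\R^d$ that are invariant under translations in the direction of a unit vector $\ve$.

Then for any $T > 0$, $E_0 > 0$, and $\eps > 0$ there is a control on $[0,T]$ such that every controlled solution with initial energy at most $E_0$ satisfies
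\begin{equation} \label{m3}
\int_\Omega \Big( \frac 12 \vr |\vu - \vu_1|^2 + P(\vr | \vr_1) \Big)(T,x) \dx \leq \eps .
\end{equation}
In particular, this holds for all constant targets $\vr_1 > 0$, $\vu_1 \in \R^d$, including $\vu_1 = 0$.
\end{Theorem}

The control depends on the initial state only through the bound $E_0$, and it works for all weak solutions at once. As $\eps \to 0$, estimate \eqref{m3} forces $\vr(T) \to \vr_1$ in $L^\gamma(\Omega)$ and $\vr \vu(T) \to \vr_1 \vu_1$ in $L^{2\gamma/(\gamma + 1)}(\Omega)$.

In the second result, the target has no symmetry.

\begin{Theorem}[{\bf Control up to a uniform motion}] \label{T2}
Let $\Omega$, $p$, and $\St$ be as in Theorem \ref{T1}. Let $(\vr_1, \vu_1)$ be any regular state and $\ve$ any unit vector.

Then for any $T > 0$ and $\eps > 0$ there is $K_0$ with the following property. For any $K \geq K_0$ and $E_0 > 0$ there is a control on $[0,T]$ such that every controlled solution with initial energy at most $E_0$ satisfies
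\[
\int_\Omega \Big( \frac 12 \vr |\vu - \vu_1 - K \ve|^2 + P(\vr | \vr_1) \Big)(T,x) \dx \leq \eps .
\]
\end{Theorem}

Smooth positive functions are dense among the non--negative elements of $L^\gamma(\Omega)$. Thus the density can be steered arbitrarily close to any such element in any positive time.

We do not obtain exact controllability, and the controls act on the whole boundary. Whether $K = 0$ is possible in Theorem \ref{T2} for every target remains open.

\section{Relative energy and tracking of regular trajectories}
\label{r}

\subsection{Relative energy}

The homogeneity of $p$ gives $p(\vr) - p'(R)(\vr - R) - p(R) = (\gamma - 1) P(\vr | R)$. It also gives
\begin{equation} \label{r1}
P(\vr | R) \gtrsim p(R) \ \ \mbox{if}\ \vr < R/2, \qquad
P(\vr | R) \gtrsim \frac{p(R)}{R} \frac{(\vr - R)^2}{\vr} \ \ \mbox{if}\ \vr \geq R/2,
\end{equation}
with constants depending only on $\gamma$. For a fixed regular state $Z = (R, \vU)$, we have $\| \vr \|^\gamma_{L^\gamma} \lesssim 1 + \E(X|Z)$. Hence \eqref{r1} and the Cauchy--Schwarz inequality yield
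\[
\| \vr - R \|_{L^1} + \| \vm - R \vU \|_{L^1} \lesssim \E(X|Z)^{1/2} + \E(X|Z).
\]
If $Z'$ is another regular state, then $\E(X|Z') - \E(X|Z)$ is an affine functional of $(\vr, \vm)$ with bounded coefficients. Its value at $X = Z$ is $\E(Z|Z')$. Therefore
\begin{equation} \label{r2}
\E(X|Z') \leq \E(Z|Z') + C(Z,Z') \big( \E(X|Z)^{1/2} + \E(X|Z) \big).
\end{equation}

\subsection{Relative energy inequality}

Let $Z = (R, \vU)$ be a regular trajectory. For $0 \leq \vr \in L^\gamma(\Omega)$ and $\vv \in W^{1,2}_0(\Omega; \R^d)$, define at each time
\begin{align}
\E &= \int_\Omega \Big( \frac 12 \vr |\vv|^2 + P(\vr | R) \Big) \dx, \qquad
\Dis = \int_\Omega \St(\nabla \vv) : \nabla \vv \dx \geq \mu \| \nabla \vv \|^2_{L^2}, \nonumber \\
\Q &= - \int_\Omega \Big( \vr\, \vv \cdot \nabla \vU \cdot \vv + (\gamma - 1) P(\vr | R) \Div \vU \Big) \dx \nonumber \\
&\quad - \int_\Omega \Big( \vr \vv \cdot \big( \partial_t \vU + \vU \cdot \nabla \vU + \nabla P'(R) \big) + \St(\nabla \vU) : \nabla \vv \Big) \dx . \label{r3}
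\end{align}
Let $(\vr, \vu)$ be a weak solution on $[t_0,t_1]$, and suppose that $\vU = \vu_B$ on $\partial \Omega$. With $\vv = \vu - \vU$, the \emph{relative energy inequality} reads
\begin{equation} \label{r4}
\ddt \E + \Dis \leq \Q + \int_\Omega p'(R) \Big( 1 - \frac{\vr}{R} \Big) \big( \partial_t R + \Div (R \vU) \big) \dx
- \int_{\partial \Omega} P(\vr_B | R) [\vu_B \cdot \vn]^- \dS .
\end{equation}
It holds in the sense of distributions in $(t_0,t_1)$, see \cite[Chapter 3]{FeNo} and \cite[Section 3.2]{FGS}. We have collected the viscous terms and dropped the non--negative outflow term on the left.

The essential upper limit of $\E$ as $t \to t_0$ is at most $\E(X(t_0) | Z(t_0))$. By weak lower semicontinuity, $\E(X(t_1) | Z(t_1))$ is at most the essential lower limit of $\E$ as $t \to t_1$.

We record a bound on $\Q$ for exact solutions. Suppose that $Z$ solves the NS system, and that $L^{-1} \leq R \leq L$ and $|\nabla \vU| + |\nabla^2 \vU| \leq L K$ for some $L, K \geq 1$. Then
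\begin{equation} \label{r5}
\Q \leq \frac 12 \Dis + C(L) \big( K \E + K^2 \E^{3/2} \big).
\end{equation}
Indeed, the first line of \eqref{r3} is $O(K \E)$. The second equals $\int_\Omega (1 - \vr/R)\, \vf \cdot \vv \dx$, where $\vf = \Div \St(\nabla \vU) = O(K)$. On the set $\{ \vr \geq R/2 \}$, the integrand is bounded by $CK ( \vr |\vv|^2 + (\vr - R)^2/\vr )$. By \eqref{r1}, this set contributes $O(K \E)$, and its complement has measure $O(\E)$. The complement therefore contributes at most
\[
C K \E^{3/4} \| \vv \|_{L^4} \leq \frac 12 \Dis + C K^2 \E^{3/2}.
\]

\subsection{Tracking by piecewise constant controls}

Sampling the boundary values of a trajectory often enough costs arbitrarily little.

\begin{Lemma}[{\bf Tracking}] \label{L4}
Let $Z = (R, \vU)$ be a regular trajectory on $[0,T]$ with $\partial_t R + \Div (R \vU) = 0$. Suppose that $\Phi$ is locally Lipschitz on $[0,\infty)$ and that
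\[
\Q \leq \frac 12 \Dis + \Phi(\E) \quad \mbox{for all}\ t,\ \vr,\ \vv .
\]
Let $y \geq 0$ solve $y' = \Phi(y)$ on $[0,T]$. Then for every $\eps > 0$ there is a control such that every controlled solution with $\E(X(0) | Z(0)) \leq y(0)$ satisfies
\[
\E(X(T) | Z(T)) \leq y(T) + \eps .
\]
\end{Lemma}

\begin{proof}
Let $h = T/N$ and $t_j = jh$. On $[t_j, t_{j+1}]$, prescribe $\vr_B = R(t_j)$ and $\vu_B = \vU(t_j)$.

Let $\Omega_h$ be the set of points of $\Omega$ within distance $\sqrt h$ of $\partial \Omega$. Choose a smooth $\zeta_h$ with values in $[0,1]$, equal to $1$ on $\partial \Omega$ and to $0$ in $\Omega \setminus \Omega_h$, with $|\nabla \zeta_h| \lesssim h^{-1/2}$. On $[t_j, t_{j+1}]$, set
\[
\vU^h = \vU - \zeta_h \big( \vU - \vU(t_j) \big).
\]
Then $\vU^h = \vu_B$ on $\partial \Omega$, $\vU^h(t_j) = \vU(t_j)$, and
\begin{equation} \label{r6}
|\vU^h - \vU| \lesssim h 1_{\Omega_h}, \qquad |\nabla (\vU^h - \vU)| \lesssim \sqrt h, \qquad |\partial_t (\vU^h - \vU)| \lesssim 1_{\Omega_h}.
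\end{equation}
Put $\vv = \vu - \vU^h$ and $Y(t) = \E(X(t) | R(t), \vU^h(t))$. Below, $\eta$ denotes quantities that tend to zero with $h$ and depend neither on $j$ nor on the solution. Since $\| \vr \|_{L^\gamma}^\gamma \lesssim 1 + Y$, H\"older's inequality gives
\begin{equation} \label{r7}
\int_{\Omega_h} \big( \vr + |\vm - \vr \vU^h| \big) \dx \leq \eta (1 + Y).
\end{equation}

Write \eqref{r4} for the pair $(R, \vU^h)$. The residual in the continuity equation is $O(\sqrt h)$, and the boundary integral is $O(h^2)$. If we replace $\vU^h$ by $\vU$ in \eqref{r3}, keeping $\vr$ and $\vv$ fixed, then by \eqref{r6} the value of $\Q$ changes by at most
\[
C \sqrt h\, (1 + Y + \Dis) + C \int_{\Omega_h} \vr |\vv| \dx .
\]
Using \eqref{r7} and the hypothesis on $\Q$, we obtain for small $h$
\[
Y' \leq \Phi(Y) + \eta (1 + Y) \quad \mbox{in}\ (t_j, t_{j+1}).
\]
At the right endpoint, \eqref{r6} and \eqref{r7} give
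\[
\E(X(t_{j+1}) | Z(t_{j+1})) \leq Y(t_{j+1}) + h \eta \big( 1 + Y(t_{j+1}) \big),
\]
and the left-hand side is the initial value of $Y$ on the next interval.

Let $z$ solve $z' = \Phi(z) + \eta (1 + z)$, $z(0) = y(0)$, with the jumps $z \mapsto z + h \eta (1 + z)$ at $t_1, \dots, t_N$. This is a perturbation of the equation for $y$ of total size $O(\eta)$. Thus $z$ exists on $[0,T]$ for small $h$, and $z(T+) \to y(T)$ as $h \to 0$. On each subinterval $Y$ is bounded, so Gronwall's lemma applied to $[Y - z]^+$ gives $Y \leq z$. Hence $\E(X(T) | Z(T)) \leq z(T+)$.
\end{proof}

Let $\Rea_T$ be the set of regular states $Z$ with the following property. For all $E_0, \eps > 0$, there is a control on $[0,T]$ such that $\E(X(T)|Z) \leq \eps$ for every controlled solution with $E(X(0)) \leq E_0$.

\begin{Lemma}[{\bf Reachable states}] \label{L5}
\ 
\begin{enumerate}
\item[(i)] $\Rea_T \subset \Rea_{T'}$ for $T' > T$.
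\item[(ii)] If $Z \in \Rea_T$ and $Z'$ is regular, then for all $E_0, \eps > 0$ some control on $[0,T]$ achieves $\E(X(T) | Z') \leq \E(Z|Z') + \eps$ whenever $E(X(0)) \leq E_0$. In particular, $Z' \in \Rea_T$ if $\inf_{Z \in \Rea_T} \E(Z|Z') = 0$.
\item[(iii)] If a regular trajectory $Z$ on $[0,\tau]$ solves the NS system and $Z(0) \in \Rea_T$, then $Z(\tau) \in \Rea_{T + \tau}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), begin with $\vu_B = 0$ on $[0, T' - T]$. By \eqref{m2}, the energy stays below $E_0$ there. Part (ii) follows from \eqref{r2}. For (iii), use \eqref{r5} and Lemma \ref{L4} with $\Phi(y) = C (y + y^{3/2})$, and note that $y(\tau) \to 0$ as $y(0) \to 0$.
\end{proof}

\section{Controllability via relative energy}
\label{c}

\subsection{Erasing the initial data}

This is the step in which the dissipative effect of expansion is used.

\begin{Proposition} \label{P1}
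For every $\sigma > 0$, we have $Z_f(\sigma) \in \Rea_{2 \sigma}$.
\end{Proposition}

\begin{proof}
Let $k$ be large and put $A = k^{1/\theta}$, so that $A^{\gamma - 1} = k^2$. With $Z^E$ from Lemma \ref{L1}, set
\[
R(t,x) = A R^E(kt, x), \qquad \vU(t,x) = k \vU^E(kt,x), \qquad - \sigma/2 \leq t \leq S/k .
\]
This is again a solution of \eqref{s2}. The fan \eqref{s4} is invariant under the scaling, so the final value of $(R, \vU)$ is $Z_f(s_*/k)$. With constants independent of $k$,
\[
R \approx A, \qquad p(R) \approx A k^2, \qquad |\nabla \vU| + |\vf| \lesssim k, \quad \mbox{where}\ \vf = \Div \St(\nabla \vU).
\]

\emph{The viscous error.} By \eqref{s2}, the second line of \eqref{r3} equals $\int_\Omega \vf \cdot \vv \dx$. On the set $\{ \vr \geq R/2 \}$, we have $\int |\vv|^2 \dx \lesssim \E/A$. By \eqref{r1}, the complement has measure at most $C \E/(A k^2)$. Poincar\'e's inequality now yields, for any $\delta > 0$,
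\begin{equation} \label{c1}
\int_\Omega |\vf \cdot \vv| \dx \leq C k \Big( \frac{\E}{A} \Big)^{1/2} + C \Big( \frac{\E}{A} \Big)^{1/2} \Dis^{1/2}
\leq \frac 12 \Dis + \Big( \delta k + \frac CA \Big) \E + \frac{C k}{\delta A}.
\end{equation}

\emph{The steady phase.} For $t \leq 0$, Lemma \ref{L1}(i) gives
\[
\int_\Omega \Big( \vr\, \vv \cdot \nabla \vU \cdot \vv + (\gamma - 1) P(\vr | R) \Div \vU \Big) \dx \geq \kappa' k \E, \qquad \kappa' = \kappa \min \{ 2, d(\gamma - 1) \}.
\]
Take $\delta = \kappa'/4$ in \eqref{c1}. For large $k$, Lemma \ref{L4} then applies on $[-\sigma/2, 0]$ with
\[
\Phi(y) = - \frac{\kappa' k}{2}\, y + \frac{Ck}{A}.
\]
Every state with $E(X) \leq E_0$ has relative energy at most $C (1 + E_0) A k^2$ with respect to $(R, \vU)(-\sigma/2)$. Here and in the next two phases, we use Lemma \ref{L4} with the tolerance $1/A$. At the end of the steady phase, the relative energy is at most
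\[
\eps_k = C (1 + E_0) A k^2 e^{- \kappa' k \sigma/4} + \frac CA .
\]

\emph{The transition.} On each of the three subintervals of $[0, S/k]$, estimate \eqref{c1} allows us to take $\Phi(y) = C k y + C k/A$. Their total length is $S/k$, so the relative energy at the end is at most $C \eps_k$.

\emph{The fan.} Now follow $Z_f(t)$ for $s_*/k \leq t \leq \sigma$. Since $Z_f$ solves \eqref{s2}, $\Div \St(\nabla \vU_f) = 0$, and $\nabla \vU_f \geq 0$, we have $\Q \leq 0$. Thus we may take $\Phi = 0$.

Altogether, we have a control that brings every solution with $E(X(0)) \leq E_0$ to a state whose relative energy with respect to $Z_f(\sigma)$ is at most $C \eps_k$. Its duration is less than $2 \sigma$ for large $k$, and we extend it to $2\sigma$ by an initial period with $\vu_B = 0$. Since $A$ is a positive power of $k$, we have $\eps_k \to 0$ as $k \to \infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

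Rotate the coordinates so that $\ve = \ve_d$, and translate them so that \eqref{s1} holds. The target $Z_1 = (\vr_1, \vu_1)$ depends only on $x'$. Modifying it outside $G$, we may suppose that it is constant for large $|x'|$, with a positive density. We have to show that $Z_1 \in \Rea_T$. Put $\sigma = T/4$.

\medskip
\noindent
{\bf Step 1. Acceleration.}
Apply Lemma \ref{L2} to the fan on the interval $[\sigma, 2\sigma]$. The solution $Z_f + K(1 - w) \ve_d$ leads from $Z_f(\sigma)$ to $Z_f(2 \sigma) + K \ve_d$. By Proposition \ref{P1} and Lemma \ref{L5}(iii),
\begin{equation} \label{c2}
Z_f(2 \sigma) + K \ve_d \in \Rea_{3 \sigma} \quad \mbox{for every}\ K .
\end{equation}

\medskip
\noindent
{\bf Step 2. Replacement of the fluid.}
Choose $\chi \in C^\infty_c(\{ x_1 > 0 \})$ with $0 \leq \chi \leq 1$ and $\chi = 1$ on $\Ov{\Omega}$. Let $Z^1$ and $Z^* = (R^*, \vU^*)$ be the smooth solutions of the NS system on $[0,t_*] \times \R^d$ with the data
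\[
Z^1(0) = Z_1, \qquad Z^*(0) = \chi Z_f(2 \sigma) + (1 - \chi) Z_1 .
\]
They do not depend on $K$. By uniqueness, $Z^1$ is independent of $x_d$.

Fix $\tau > 0$ with $2 \tau \leq \min \{ t_*, \sigma \}$. By Galilean invariance,
\[
Z^*_K(t,x) = \big( R^*(t, x - K t \ve_d),\ \vU^*(t, x - K t \ve_d) + K \ve_d \big)
\]
solves the NS system. In $\Ov{\Omega}$, it starts from the state \eqref{c2}. Hence $Z^*_K(\tau) \in \Rea_{3 \sigma + \tau}$ by Lemma \ref{L5}(iii).

As $Z^1$ is invariant under translations in $x_d$, Lemma \ref{L3} with $y = - K \tau \ve_d$ gives
\[
\E \big( Z^*_K(\tau) \,\big|\, Z^1(\tau) + K \ve_d \big) \leq C_\Lambda e^{- \Lambda K \tau} \quad \mbox{for all}\ \Lambda > 0,\ K \geq 1 .
\]
By Lemma \ref{L5}(ii), for any $E_0$, $\Lambda$, and $K$ there is a control on $[0, 3\sigma + \tau]$ such that
\begin{equation} \label{c3}
\E \big( X(3 \sigma + \tau) \,\big|\, Z^1(\tau) + K \ve_d \big) \leq 2 C_\Lambda e^{- \Lambda K \tau}
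\end{equation}
for all controlled solutions with $E(X(0)) \leq E_0$. The constant $C_\Lambda$ is independent of $K$ and $E_0$.

\medskip
\noindent
{\bf Step 3. Braking.}
Apply Lemma \ref{L2} to $Z^1$ on $[\tau, 2 \tau]$. The function $w$ it provides is independent of $K$. The solution $Z^1 + K w \ve_d$ leads from $Z^1(\tau) + K \ve_d$ to $Z^1(2 \tau)$. Its density does not depend on $K$, and the first two space derivatives of its velocity are $O(K)$. By \eqref{r5}, Lemma \ref{L4} applies with
\[
\Phi(y) = C_1 \big( K y + K^2 y^{3/2} \big),
\]
where $C_1$ is independent of $K$ and $\Lambda$.

Choose $\Lambda = 2 C_1 + 1$ and $y(0) = 2 C_\Lambda e^{- \Lambda K \tau}$, as in \eqref{c3}. As long as $y \leq K^{-2}$, we have $y' \leq 2 C_1 K y$, and therefore
\[
y(t) \leq 2 C_\Lambda e^{- K \tau} \quad \mbox{for}\ t \leq \tau .
\]
For large $K$, the right-hand side is smaller than $K^{-2}$. Thus $y$ exists on $[0,\tau]$ and obeys this bound there. We obtain a control on $[0, 3 \sigma + 2 \tau]$ for which
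\[
\E \big( X(3 \sigma + 2 \tau) \,\big|\, Z^1(2 \tau) \big) \leq 3 C_\Lambda e^{- K \tau}.
\]
Since $K$ can be taken arbitrarily large, $Z^1(2 \tau) \in \Rea_{3 \sigma + 2 \tau} \subset \Rea_T$.

\medskip
This holds for all small $\tau > 0$, and $Z^1(2 \tau) \to Z_1$ uniformly as $\tau \to 0$. Lemma \ref{L5}(ii) gives $Z_1 \in \Rea_T$, which completes the proof. \qed

\subsection{Proof of Theorem \ref{T2}}

Fix $\ell > \operatorname{diam} \Omega$, so that $\Ov{\Omega}$ and $\Ov{\Omega} - \ell \ve$ are disjoint. Choose smooth initial data with positive density that equal $(1,0)$ on $\Ov{\Omega}$ and outside a compact set, and equal $(\vr_1, \vu_1)(\cdot + \ell \ve)$ on $\Ov{\Omega} - \ell \ve$. Let $(R^*, \vU^*)$ be the corresponding smooth solution of the NS system on $[0,t_*] \times \R^d$, and put
\[
Z_K(t,x) = \big( R^*(t, x - K t \ve),\ \vU^*(t, x - K t \ve) + K \ve \big).
\]
In $\Ov{\Omega}$, this solution starts from the constant state $(1, K \ve)$, which belongs to $\Rea_{T/2}$ by Theorem \ref{T1}. If $\ell/K \leq \min \{ t_*, T/2 \}$, then $Z_K(\ell/K) \in \Rea_T$ by Lemma \ref{L5}.

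The time derivatives of $R^*$ and $\vU^*$ are bounded. Hence $Z_K(\ell/K)$ differs from $(\vr_1, \vu_1 + K \ve)$ by $O(1/K)$ uniformly in $\Ov{\Omega}$, and
\[
\E \big( Z_K(\ell/K) \,\big|\, \vr_1, \vu_1 + K \ve \big) \leq C K^{-2} \leq \eps/2
\]
for all $K \geq K_0$, with $K_0$ independent of $E_0$. The conclusion follows from Lemma \ref{L5}(ii). \qed

\end{document}
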